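\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb{R}}
\def\n{\mathbf{n}}
\def\m{\mathbf{m}}
\def\mm{\mathfrak{m}}
\def\ee{\mathfrak{e}}
\def\KK{\mathcal{K}}
\def\BB{\mathcal{B}}
\def\PP{\mathcal{P}}
\def\curv{\operatorname{curv}}
\def\dv{\operatorname{div}}

\begin{document}

\title[Singularities of gravity-capillary waves]{Finite-time singularities of three-dimensional gravity-capillary water waves under arbitrarily small forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that deep water at rest, subject to gravity and surface tension, can be driven to a singularity in finite time by an arbitrarily small applied pressure. The pressure is small in any prescribed Sobolev norm, and the force it exerts stays small after integration over the whole lifespan. The flow is irrotational, and its slope and velocity remain small, but the curvature of the surface blows up at one point.

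The singularity is produced by an infinite cascade of resonant three-wave interactions. In each stage one wave packet amplifies many negligibly small waves, and these lift another packet to a much higher frequency, where the process restarts. Gravity is what allows the cascade to begin from small data.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Is still water stable? For deep water in three dimensions, with gravity and surface tension, Deng, Ionescu, Pausader and Pusateri \cite{DIPP} proved that small, smooth and \emph{localized} disturbances give global solutions that decay. The main obstacle in their work is the large set of three-wave resonances. Here we prove that, when smallness is measured in translation invariant norms, these resonances can destroy the regularity of the surface.

\subsection{Water waves with an applied pressure}

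The fluid occupies the region $\{(x,y)\in\R^2\times\R: y<h(t,x)\}$. Its velocity is $\nabla\Phi$, where $\Phi$ is harmonic and decays at infinity. By scaling, we set gravity and surface tension equal to $1$. If a pressure $P(t,x)$ acts on the surface, the boundary conditions at $y=h$ are
\begin{equation}\label{WW}
\begin{split}
\KK(h,\Phi)&:=\partial_th+\nabla h\cdot\nabla_x\Phi-\partial_y\Phi=0,\\
\BB(h,\Phi)&:=\partial_t\Phi+\tfrac12|\nabla\Phi|^2+h-\curv(h)=-P,
\end{split}
\qquad \curv(h):=\dv\frac{\nabla h}{\sqrt{1+|\nabla h|^2}}.
\end{equation}
Let $\phi$ be the trace of $\Phi$ on the surface and $\mathcal U=\langle\nabla\rangle h+i|\nabla|^{1/2}\phi$. Then
\[
(\partial_t+i\Lambda)\mathcal U=\mathcal N(\mathcal U)-i|\nabla|^{1/2}P,\qquad \Lambda(\xi)=\sqrt{|\xi|+|\xi|^3},
\]
with $\mathcal N$ at least quadratic. So the norm of $|\nabla|^{1/2}P$ in $L^1_tH^s$ plays the same role for the forcing as $\|\mathcal U(0)\|_{H^s}$ does for the data.

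\subsection{The main theorem}

\begin{theorem}[Blow-up from rest]\label{Main}
Let $s\geq10$ be an integer and let $\varepsilon_0>0$. There are $T\in(0,\infty)$, a pressure $P\in C([0,T];H^{s+1})$ with
\begin{equation}\label{small}
\sup_{t\le T}\|P(t)\|_{H^{s+1}}+\int_0^T\big\||\nabla|^{1/2}P(t)\big\|_{H^s}\,dt\le\varepsilon_0,
\end{equation}
and a solution $(h,\phi)\in C^\infty([0,T);H^\infty\times H^\infty)$ of \eqref{WW} with $h(0)=\phi(0)=0$, such that
\begin{equation}\label{blow}
\lim_{t\to T}\ \sup_{|x|<r}|\curv(h)(t,x)|=\infty\qquad\text{for every }r>0.
\end{equation}
Moreover $|h|+|\nabla h|+|\nabla\Phi|\le\varepsilon_0$ for all $t<T$, and $h,\phi,P$ extend smoothly to $[0,T]\times(\R^2\setminus\{0\})$.
\end{theorem}

\begin{remark}
(i) The linearized equation with the same pressure has $\|\mathcal U(t)\|_{H^s}\le\varepsilon_0$ at all times. The singularity is therefore a nonlinear effect, and it forms far below the regularity of the forcing.

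(ii) In particular, the theorem of \cite{DIPP} has no counterpart in any unweighted space $H^s$ that is stable under small $L^1_tH^s$ source terms.

(iii) We do not prove blow-up for $P=0$, which remains open for small Sobolev data. Also, at the singular point the pressure has arbitrarily high but finite regularity in $x$, and we claim only continuity in $t$. We use it to create the first waves, to balance the non-oscillating part of Bernoulli's law, and to absorb errors that are smaller than any prescribed power of the wavelength.
\end{remark}

\subsection{Background}

\subsubsection{Regularity}
For the local theory with surface tension we refer to Alazard--Burq--Zuily \cite{ABZ}, and for breakdown criteria to de Poyferr\'e--Nguyen \cite{PN}. In three dimensions, small localized data give global solutions for gravity waves \cite{GMS,Wu}, capillary waves \cite{GMSC} and gravity-capillary waves \cite{DIPP}. For gravity waves, which have no nontrivial three-wave resonances, Ifrim--Pineau--Tataru \cite{IPT} recently removed the localization hypothesis. For periodic gravity-capillary waves, see Feola--Montalto--Murgante \cite{FMM}. The generation of small waves by a pressure was studied in \cite{ABH,Zhu}.

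\subsubsection{Growth and singularities}
Large waves can self-intersect while staying smooth \cite{CCFGG,CS}. Carballeira et al.\ \cite{CCGGP} constructed self-similar two-dimensional capillary waves that are wedge-like at infinity and form a corner. Near rest, Langella--Maspero--Murgante--Terracina \cite{LMMT} proved large but finite growth of Sobolev norms for periodic gravity waves with constant vorticity. A cascade of capillary waves through three-wave resonances was predicted by Zakharov--Filonenko \cite{ZF}. We know of no earlier proof that such a cascade can produce a singularity.

Blow-up by successive amplification of oscillations, with the errors placed in a force, was developed for the Euler equations by C\'ordoba--Mart\'inez-Zoroa \cite{CMZ}. See \cite{LR,Zheng,ABC} for the recent constructions for Navier--Stokes and Euler, including those of OpenAI. Designed chains of resonances appear in Colliander--Keel--Staffilani--Takaoka--Tao \cite{CKSTT}. The idea of a circuit of quadratic gates that builds a smaller copy of itself is due to Tao \cite{Tao}.

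\subsection{Main ideas}

We use wave packets in the regime of weakly nonlinear geometric optics; compare \cite{JMR,SW}. Three resonant packets interact through a semilinear system which, on $\R^2$, is critical in $L^2$. The relevant norm at frequency $\lambda\gg1$ is $\lambda\cdot(\text{energy})^{1/2}$, so a fixed amount of energy becomes more nonlinear as its frequency rises.

\emph{Amplifiers.} Each new resonance needs a wave with an exactly tuned frequency. A thin packet of high enough amplitude amplifies such a wave from an exponentially small seed, as in an optical parametric amplifier \cite{ABDP}. We prescribe the output and solve for the seed, which removes the instability from the estimates. A chain of amplifiers can deliver a wave in any direction to any sufficiently late point.

\emph{The ladder.} A weak signal absorbs $N$ such helper waves, one after another. Each step is a complete adiabatic conversion, as in \cite{SOAS,BDF}. The frequency rises by a factor $N^{2/3}$, and the square of the critical norm by $N^{7/3}$. This gain allows the signal to serve as the amplifier for a larger next stage. We steer its frequency along a logarithmic spiral, which compresses the packet, so that the stages accumulate at one point of space-time.

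\emph{Starting.} A small Sobolev norm forces a small critical norm, so the first stage needs a degenerate resonance. Gravity provides one: a short capillary wave resonates with a long gravity wave travelling in the same direction (Benney \cite{Benney}; these chains of triads also appear in \cite{DIP}). The helpers can then be made narrow, and their total energy is small.

\subsection{Organization}
Section \ref{SecProp} reduces the theorem to two propositions. Section \ref{SecGates} treats the two kinds of interaction, and sections \ref{SecShapes}--\ref{SecZero} assemble them into a cascade. The propositions are proved in sections \ref{SecWKB} and \ref{SecKin}. The facts we need about the dispersion relation are in section \ref{SecPhase}.

\section{The main propositions}\label{SecProp}

\subsection{Parameters}
We use absolute constants $D\ll C_1\ll C_2\ll C_3$, then a small $\theta=\theta(s)$, and finally a large integer $N_0$. An exponent $C$ never depends on $s$ or $\theta$, and in sections \ref{SecShapes}--\ref{SecZero} it does not depend on $C_1,C_2,C_3$ either. Exponents $C_\theta$ and implicit constants may depend on $s$ and $\theta$, but not on $N_0$ or on the stage.

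Stage $n\ge0$ has a large integer $N_n$, a unit of frequency $\lambda_n$ and a unit of length $L_n$. Set
\[
\eta_n=(\lambda_nL_n)^{-1},\qquad B_n=N_n^{(C_3+10)\theta},\qquad A_n=B_n^{1/(100D)},\qquad y_n=\lambda_n^{-1}N_n^{-2}.
\]
The construction will give
\begin{equation}\label{rec}
\begin{gathered}
\lambda_0=1,\quad L_0=N_0^{1/\theta},\qquad N_1=\lfloor N_0^{2/3}\rfloor,\quad\lambda_1\approx N_0,\quad L_1\approx L_0N_0^{-5/8},\\
N_{n+1}=\lfloor N_n^{1+\theta}\rfloor,\qquad\lambda_{n+1}\approx\lambda_nN_n^{2/3},\qquad L_{n+1}\approx L_n/B_n\qquad(n\ge1).
\end{gathered}
\end{equation}
By induction, $L_n\to0$, $\lambda_n\ge N_n$ for $n\ge1$, and
\begin{equation}\label{par}
\eta_n\le N_n^{-1/(2\theta)},\qquad L_n\ge N_n^{-C_3-11},\qquad \lambda_n+L_n+N_0\le N_n^{C_\theta}.
\end{equation}
Within a stage we omit the index $n$.

\subsection{Statements}
Given radii with $r_{n+1}\le r_n/100$, and $r_{-1}=\infty$, let
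\[
\Omega_n=\{r_n/8\le|x|\le r_{n-1}/4\},\qquad \mathcal L_n=\Omega_n\times\{|y|\le y_{n+1}/2\}.
\]

\begin{proposition}[Approximate solutions]\label{PropApp}
Let $\theta$ be small, let $K\ge1$, and let $N_0$ be large. There are $T\le N_0^{C_\theta}$, radii $r_n\ge L_n$ as above, and functions $h^\circ,\Phi,P^\circ$ that vanish near $t=0$ and are smooth for $t\le T$ except at $(t,x)=(T,0)$. The function $\Phi$ is harmonic near $\{y\le0\}\cup\bigcup_n\mathcal L_n$ and decays at infinity. The following bounds hold on $[0,T]\times\mathcal L_n$.

(i) The derivatives of order $k$ of $h^\circ$ and $\Phi$ are $\lesssim N^{C_\theta(k+1)}\langle x\rangle^{-3}$, with $C_\theta$ independent of $K$. Also $\lambda|h^\circ|+|\nabla h^\circ|+\lambda^{-1/2}|\nabla\Phi|\lesssim\eta N^C$.

(ii) There is a vector field $\Xi$, vanishing at $t=0$ and obeying the same bounds on derivatives of order $k$, such that $\mathcal W:=\nabla\Phi-(\partial_t+\nabla\Phi\cdot\nabla)\Xi$ satisfies
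\[
\lambda|\Xi|+|\nabla\Xi|+\int_0^T\sup_{\mathcal L_n}\big(\lambda|\mathcal W|+|\nabla\mathcal W|\big)\,dt\lesssim\eta N^C.
\]

(iii) The functions $\KK(h^\circ,\Phi)$ and $\BB(h^\circ,\Phi)+P^\circ$, and their derivatives up to order $K$, are bounded by $N^{-K}\langle x\rangle^{-3}$.

(iv) If $n\ge1$ then $\sup_{\Omega_n}|\curv(h^\circ)(t)|\gtrsim L_n^{-1}$ for all $t$ close enough to $T$.

Finally $P^\circ\in C([0,T];H^{s+1})$, and its norms in \eqref{small} tend to $0$ as $N_0\to\infty$.
\end{proposition}

\begin{proposition}[The exact surface]\label{PropKin}
If $K$ is large in terms of $s$ and $\theta$, there is $h\in C^\infty([0,T);H^\infty)$, smooth up to $t=T$ for $x\ne0$, such that $h(0)=0$, $\KK(h,\Phi)=0$ and
\[
|\partial_x^\alpha(h-h^\circ)|\le N_n^{-K/2}\langle x\rangle^{-3}\qquad\text{on }\Omega_n,\quad|\alpha|\le s+5.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{Main}]
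Define $P=-\BB(h,\Phi)$, so that \eqref{WW} holds exactly. On $\Omega_n$, the function $P-P^\circ$ and its first $s+2$ spatial derivatives are $\lesssim N_n^{C_\theta-K/2}\langle x\rangle^{-3}$. For large $K$ these bounds are summable in $n$, also after multiplication by $T$. This gives \eqref{small} and the continuity of $P$. Part (iv) gives \eqref{blow}. The bounds on $h$, $\nabla h$ and $\nabla\Phi$ follow from (i), \eqref{par}, the identity $\lambda^{1/2}\eta=(\eta/L)^{1/2}$, and the maximum principle.
\end{proof}

\subsection{Definitions and notation}\label{SecNot}

\subsubsection{Formal series}
Our functions depend on $N_0$, on the stage and on an interaction within it, and all bounds are uniform in these choices. A \emph{class} of functions is given by countably many seminorms and a support condition, which may contain an unspecified constant. We write $f=O(\varpi)$ if each seminorm is $\lesssim\varpi$ and the support condition holds. A function is \emph{negligible} if each seminorm is $\lesssim_jN^{-j}$ for every $j$.

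We work with series $\sum f_j$, where $f_j=O(N^{-m_j})$ and $m_j\to\infty$. Two series are identified if their partial sums agree to arbitrarily high order. Continuous multilinear operations act on series, even when they lose derivatives. A map is \emph{$\varpi$-Lipschitz} if a change $O(N^{-m})$ of its argument changes its value by $O(\varpi N^{-m})$. A \emph{contraction} is an $N^{-c}$-Lipschitz self-map with $c>0$. It has a unique fixed point, given by iteration.

Only at the end do we truncate each series, after $j(N)$ terms. If $j(N)\to\infty$ slowly enough, the identities between series become identities modulo negligible functions, and all support constants are at most $\log N$.

\subsubsection{Packets and gates}
In a given stage we use the slow variables $X=x/L$ and $\tau=\lambda^{1/2}t/L$. Frequencies are measured in the unit $\lambda$, so that the dispersion relation and the group velocity are
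\[
\omega(\xi)=(g|\xi|+|\xi|^3)^{1/2},\qquad g=\lambda^{-2},\qquad v(\xi)=\nabla\omega(\xi).
\]
A \emph{packet} $e$ consists of a frequency $\xi_e$, a line in space-time with direction $V_e=\partial_\tau+v_e\cdot\nabla_X$, and an envelope $a_e(\tau,X)$ supported near this line. Its contribution to $h$ is
\begin{equation}\label{first}
\lambda^{-1}\eta\,\mathfrak h_ea_ee^{i\Theta_e}+\text{c.c.},\qquad\mathfrak h_e=(|\xi_e|/2\omega_e)^{1/2},\qquad\Theta_e=(\xi_e\cdot X-\omega_e\tau)/\eta.
\end{equation}
A \emph{gate} is a point where the lines of three packets meet, with $\xi_0=\xi_1+\xi_2$ and $\omega_0=\omega_1+\omega_2$. As we show in section \ref{SecWKB}, the leading equations near a gate are
\begin{equation}\label{TW}
V_0a_0=-i\mm a_1a_2,\qquad V_1a_1=-i\mm a_0\bar a_2,\qquad V_2a_2=-i\mm a_0\bar a_1.
\end{equation}
Here, if $c_{jk}$ is the cosine of the angle between $\xi_j$ and $\xi_k$,
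\begin{equation}\label{coup}
\mm=\mathfrak h_0\mathfrak h_1\mathfrak h_2\big[\omega_1\omega_2(1+c_{12})-\omega_0\omega_1(1-c_{01})-\omega_0\omega_2(1-c_{02})\big].
\end{equation}

Fix an even function $\varphi\in C_c^\infty(-1,1)$ with $0\le\varphi\le1$ and $\varphi=1$ on $[-1/2,1/2]$. A \emph{slab} of strength $\alpha$, thickness $w$, length $\ell$ and unit normal $\n$ is the envelope
\[
(\alpha/w)\,\varphi(\n\cdot X'/w)\,\varphi(\n^\perp\cdot X'/\ell),
\]
where $X'$ is the position relative to the line of the packet.

\section{Three-wave interactions}\label{SecGates}

We solve \eqref{TW}, with small source terms $F$, in two regimes. The gate is at the origin. All normalizing factors will lie between $N^{-C}$ and $N^C$, and the sources are supported in a time interval of length at most $N^C$.

\subsection{Amplifiers}
Call the packets $0,1,2$ the \emph{pump}, the \emph{output} and the \emph{idler}. Their velocities are bounded and not collinear. We may assume $\mm>0$, by changing the sign of $a_2$. The incoming pump is a slab with parameters $\alpha_0,w_0,\ell_0,\n$. We assume that $c_j:=\n\cdot(v_j-v_0)>0$ for $j=1,2$, and $c_2\approx1$.

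The output is described by an amplitude $U$, lengths $w_1\le\ell_1$, and a unit vector $\n'$. Put $\gamma_j=|\n'\cdot(v_j-v_1)|$, and assume $\gamma_0>0$ and $\gamma_2\approx1$. Let $\m\perp v_1-v_0$ be a unit vector, and introduce
\[
\rho=\frac{\n'\cdot(X-v_1\tau)}{w_1},\qquad\sigma=\frac{\gamma_2\,\n\cdot(X-v_0\tau)}{c_2w_1},\qquad\zeta=\frac{\m\cdot(X-v_0\tau)}{\ell_1},
\]
\[
a_1=Uu_1,\qquad\bar a_2=iU\sqrt{c_1/c_2}\,u_2,\qquad a_0=\frac{\gamma_2\sqrt{c_1/c_2}}{\mm w_1}\,p.
\]
Then \eqref{TW} with sources becomes
\begin{equation}\label{amp}
\partial_\sigma u_1=pu_2+F_1,\qquad(\partial_\sigma+\mathsf Y)u_2=\bar pu_1+F_2,\qquad\pm\partial_\rho p=-\kappa u_1\bar u_2+F_0,
\end{equation}
where $\mathsf Y=\pm\partial_\rho+O(1)\partial_\zeta$ has constant coefficients. On the flat part of the slab, the incoming pump $p^{in}$ equals $p_0(\sigma):=\Gamma w^{-1}\varphi(\sigma/w)$. The parameters are
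\begin{equation}\label{amppar}
\Gamma=\frac{\mm\alpha_0}{\sqrt{c_1c_2}},\qquad w=\frac{\gamma_2w_0}{c_2w_1},\qquad\kappa=\frac{(\mm Uw_1)^2}{\gamma_0\gamma_2}.
\end{equation}

Fix $Q\ge1$ and let $G(\sigma)=\int_\sigma^\infty p_0$. The seminorms of the \emph{class of the amplifier} are the weighted suprema of all derivatives along the fields
\[
Q^{-1}\partial_\rho,\qquad Q^{-1}\partial_\zeta,\qquad wA^{-1}\partial_\sigma.
\]
For $j=1,2$, the derivatives of $u_j$ and $F_j$ are measured against the weight $e^{-G}$. These functions are supported in $\sigma\ge-3w$, within a bounded distance, in the coordinates $(\rho,\sigma,\zeta)$, of the line of packet $j$. The functions $p$ and $F_0$ carry no weight, and are supported within a bounded distance of the support of $p^{in}$.

\begin{lemma}\label{LemAmp}
Assume that
\begin{equation}\label{amphyp}
\Gamma\approx A,\qquad\kappa+wQ\lesssim A^{-1},\qquad p^{in}=p_0\ \text{ for }|\zeta|\le A.
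\end{equation}
Let $f(\rho,\zeta)=O(1)$ have bounded support, and let $F=O(\eta^{1/2})$. There are series $u_1,u_2=O(1)$ and $p=p^{in}+O(A^{-1})$ that solve \eqref{amp} up to $O(e^{-cA})$, with $p=p^{in}$ in the past and $u_1=f$ in the future. They are $N^C$-Lipschitz functions of $(f,F)$.

The same holds for any number of translates of the output, provided that they cross the flat part of the pump at values of $\zeta$ at least $A$ apart, and that their outputs and idlers do not meet.
\end{lemma}

\begin{proof}
Let $\psi(\sigma)=\varphi(\sigma/2w)$ and $\varrho=1+w^{-1}\mathbf 1_{|\sigma|\le2w}$. Consider first, for $\sigma\ge-3w$,
\begin{equation}\label{lin}
\partial_\sigma u_1-p_0u_2=f_1,\qquad(\partial_\sigma+(1-\psi)\mathsf Y)u_2-p_0u_1=f_2,
\end{equation}
with $u_2=0$ at $\sigma=-3w$ and $u_1=f$ for large $\sigma$. We claim that
\begin{equation}\label{linest}
\sup e^G(|u_1|+|u_2|)\lesssim\sup|f|+\int e^G\sup_{\rho,\zeta}(|f_1|+|f_2|)\,d\sigma.
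\end{equation}
Outside $[-w,w]$ the equations decouple and $G$ is locally constant. There we integrate $u_1$ backward and $u_2$ forward. On $[-w,w]$ we have an ordinary differential system, with $u_2(-w)$ and $u_1(w)$ given. The functions $u_\pm=u_1\pm u_2$ satisfy
\[
(e^{\pm G}u_\pm)'=e^{\pm G}(f_1\pm f_2).
\]
Integrate $u_+$ backward from $w$ and $u_-$ forward from $-w$. Since $G$ decreases, this bounds $e^Gu_\pm$ by the sources and by the two numbers $u_+(w)$ and $(e^Gu_-)(-w)$. The boundary conditions give a linear system for these numbers, with bounded entries and determinant $1+e^{-2G(-w)}$. This proves \eqref{linest}.

Derivatives in $\rho$ and $\zeta$ commute with \eqref{lin}. The derivatives $wA^{-1}\partial_\sigma$ are bounded from the equations, because $wA^{-1}(p_0+\varrho+Q)\lesssim1$. The support conditions are preserved. So sources of size $\varrho e^{-G}$ with bounded support give solutions of size $O(1)$, and the sources $F$ cost a factor $N^C$.

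Now write $p=p^{in}+p'$. Let $\chi(\sigma/w)$ be a cutoff that vanishes for $\sigma\le-3w$ and equals $1$ for $\sigma\ge-2w$. Take
\[
f_1=p'u_2+F_1,\qquad f_2=\bar p'u_1-\psi\mathsf Yu_2+F_2,\qquad\pm\partial_\rho p'=-\kappa\chi u_1\bar u_2+F_0,
\]
integrating the last equation from the past. The products $u_1\bar u_2$, $p'u_2$ and $\bar p'u_1$ have bounded support, and $\psi\mathsf Yu_2$ has size $wQ\varrho e^{-G}$. By \eqref{amphyp} this defines a contraction for $(u_1,u_2)$. Finally, multiply $u_1,u_2$ by $\chi$. The errors are $O(e^{-cA})$, since $G\approx A$ for $\sigma\le-w$. Translates with disjoint supports are treated at the same time, with the same estimates.
\end{proof}

\subsection{Converters}
Now a \emph{signal} $a$ absorbs a \emph{helper} $k$ and becomes a signal $b$, with $\xi_b=\xi_a+\xi_k$ and $\mm>0$. The signal has a shape matrix $M$ and an amplitude $U$. The helper has a thickness $W$ and a unit normal $\n$, with $c_a:=\n\cdot(v_a-v_k)>0$ and $c_b:=\n\cdot(v_b-v_k)>0$. Put
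\[
z=M^{-1}(X-v_a\tau),\qquad\sigma=\n\cdot(X-v_k\tau)/W,
\]
and write the three envelopes as
\begin{equation}\label{convamp}
Uu_a,\qquad U\sqrt{c_a/c_b}\,u_b,\qquad\frac{A\sqrt{c_ac_b}}{\mm W}\,p.
\end{equation}
For two constant unit vector fields $\mathsf D,\mathsf E$ in the variable $z$, the system becomes
\begin{equation}\label{conv}
\partial_\sigma u_a=-iA\bar pu_b+F_a,\quad(\partial_\sigma+\nu\mathsf D)u_b=-iApu_a+F_b,\quad\mathsf Ep=-i\frac\kappa A\bar u_au_b+F_k,
\end{equation}
\begin{equation}\label{convpar}
\nu=\frac{W|M^{-1}(v_b-v_a)|}{c_b},\qquad\kappa=\frac{\mm^2U^2W}{c_b|M^{-1}(v_a-v_k)|}.
\end{equation}
The incoming helper is
\[
p^{in}=\varphi(\sigma)e^{\pm iA\sigma^2}\varphi(\m\cdot Mz/\ell),
\]
where $\m\perp v_a-v_k$ is a unit vector and $\ell\ge10|M^T\m|$. The last factor is $1$ for $|z|\le3$. We call the sign in the exponent the \emph{chirp}. Note that $z-\nu\sigma\mathsf D=(\mathsf TM)^{-1}(X-v_b\tau)$, where
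\begin{equation}\label{T}
\mathsf T=I+c_a^{-1}(v_b-v_a)\otimes\n,\qquad\det\mathsf T=c_b/c_a.
\end{equation}
So the new shape matrix is $\mathsf TM$, and the \emph{action} $\mathcal A=U^2\det M$ is unchanged.

Take the chirp to be $+$; in the other case all phases change sign. Let
\[
\ee=\sqrt{\sigma^2+\varphi(\sigma)^2},\qquad\jmath(\sigma)=\tfrac12\int_{-\infty}^\sigma(1+\sigma'/\ee),\qquad\tilde z=z-\nu\jmath(\sigma)\mathsf D,
\]
\[
\vartheta_a=-\int_{-\infty}^\sigma(\ee+\sigma'),\qquad\vartheta_k=\sigma^2,\qquad\vartheta_b=\vartheta_a+\vartheta_k.
\]
For $\sigma\le-1$ we have $\jmath=\vartheta_a=0$. For $\sigma\ge1$ we have $\jmath=\sigma$, and $\vartheta_b$ is constant.

In the \emph{class of the converter}, the envelope and the source of $e\in\{a,b,k\}$ are $e^{iA\vartheta_e}$ times a function with bounded derivatives along the fields $\partial_\sigma,\partial_{z_1},\partial_{z_2}$. The three supports lie, respectively, in
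\[
\{\sigma\le1,\ |\tilde z|\le2\},\qquad\{\sigma\ge-1,\ |\tilde z|\le2\},\qquad\{|\sigma|\le1,\ |\m\cdot Mz|\le\ell\}.
\]
In particular, nothing remains of $a$ after the gate.

\begin{lemma}\label{LemConv}
Assume $\nu+\kappa\lesssim A^{-1}$. Let $f(z)=O(1)$ be supported in $|z|\le2$, and let $F=O(\eta^{1/2})$. Then \eqref{conv} has a series solution of size $O(1)$, with $u_a=f$ and $p=p^{in}$ in the past. It is $N^C$-Lipschitz in $(f,F)$. In the future $u_b=f_+(\tilde z)$, where
\begin{equation}\label{step}
f_+=c\,\big(f\pm i\kappa\beta\,f\,\mathsf E^{-1}|f|^2+\mathcal R(f)+\mathcal R'(f,F)\big).
\end{equation}
Here $|c|=1$, the sign is the chirp, $\beta=O(1)$ is real and depends only on $A$, and $\mathsf E^{-1}$ is integration from the past. The map $\mathcal R$ has size and Lipschitz constant $\nu^2+\kappa^2$. The map $\mathcal R'$ has size and Lipschitz constant in $f$ at most $\eta^{1/2}N^C$.
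\end{lemma}

\begin{proof}
Let $u=(e^{-iA\vartheta_a}u_a,e^{-iA\vartheta_b}u_b)$ and $p=p^{in}+\kappa A^{-1}e^{iA\sigma^2}\pi$. In the variables $(\sigma,\tilde z)$, and omitting the sources, we get
\[
\partial_\sigma u+iA(\mathsf H-\ee)u+\nu\begin{pmatrix}-\jmath'&0\\0&1-\jmath'\end{pmatrix}\mathsf Du=-i\kappa\begin{pmatrix}0&\bar\pi\\\pi&0\end{pmatrix}u,\qquad\mathsf H=\begin{pmatrix}-\sigma&\varphi\\\varphi&\sigma\end{pmatrix},
\]
with $\pi=-i\mathsf E^{-1}(\bar u^{(1)}u^{(2)})$. The matrix $\mathsf H$ has smooth real unit eigenvectors $e_\pm$ with eigenvalues $\pm\ee$, and $\ee\gtrsim1$. We can take $e_+=(1,0)$ for $\sigma\le-1$ and $e_+=(0,1)$ for $\sigma\ge1$. Write $u=u_+e_++u_-e_-$, with $u_-$ supported in $|\sigma|\le1$. Then
\[
\partial_\sigma u_+=-(e_+\cdot e_-')u_-+\cdots,\qquad u_-=(2iA\ee)^{-1}\big(\partial_\sigma u_-+(e_-\cdot e_+')u_++\cdots\big).
\]
The dots stand for the sources and for terms with a factor $\nu$ or $\kappa$. The latter terms, and the $e_-$ component of the source, are supported in $|\sigma|\le1$. Insert the second equation in the first and integrate from the past. The result is a contraction that preserves the supports. Its fixed point is the solution.

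Let $F=0$. Then $f_+$ is a formal power series in $A^{-1},\nu,\kappa$, whose coefficients are continuous polynomial expressions in $f$. It remains to find the terms of degree at most one in $(\nu,\kappa)$.

If $\nu=0$, then $|u|$ is independent of $\sigma$. The term of degree zero is thus $cf$ with $|c|=1$. The term linear in $\kappa$ is a constant times $cf\,\mathsf E^{-1}|f|^2$, and the constant is imaginary because $|f_+|=|f|$. The symmetry $(u_a,u_b,p)\mapsto(\bar u_a,-\bar u_b,\bar p)$ shows that it changes sign with the chirp.

If $\kappa=0$, replace $\nu\mathsf D$ by $i\varsigma$ with $\varsigma\in\R$. Since $\int_{-1}^1(\jmath'-1/2)=0$, the transfer matrix over $[-1,1]$ is a constant times the transfer matrix $\mathsf U(\varsigma)$ of the real symmetric Hamiltonian $A\mathsf H+\frac\varsigma2\operatorname{diag}(-1,1)$. The change $(\sigma,\varsigma)\mapsto(-\sigma,-\varsigma)$ conjugates this Hamiltonian by the matrix $\mathsf J$ that exchanges the two coordinates. Hence $\mathsf U(\varsigma)^T=\mathsf J\mathsf U(-\varsigma)\mathsf J$, and $\mathsf U_{21}$ is even in $\varsigma$. The evolution is unitary, so our series is the asymptotic expansion of the exact solution. The term linear in $\nu$ therefore vanishes.
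\end{proof}

\section{The cascade, I: frequencies and shapes}\label{SecShapes}

Fix a stage $n\ge1$, so that $g\le N^{-2}$. The constants $D,\mu_*,\mu^*$ are those of Lemma \ref{LemChain}. The stage begins with one packet, the \emph{source slab}. It has frequency $(\mu^*,0)$, strength $A$, thickness $1$ and length $\approx N^{9/8}$, and its normal makes an angle $o(1)$ with the first axis. We design gates that produce the source slab of stage $n+1$.

\subsection{The ladder}
Start with a signal frequency $\xi_0$ of modulus $\mu_*$. For $1\le j\le N$ let $\xi_j=\xi_{j-1}+k_j$, where $k_j$ is the unit vector of Lemma \ref{LemUnb} with a sign $\iota_j$. We rotate the whole sequence so that $\xi_N$ points along the first axis. Let $\epsilon_j=|\xi_{j-1}|^{-1/2}$. Since $\omega(\xi_j)$ grows by $1+O(g)$ at each step, $\epsilon_j^3=j^{-1}+O(j^{-2})$.

For $j<N$ we use a converter whose normal is $(1,1)/\sqrt2$ in the frame with first axis along $\xi_{j-1}$. Write $\mathsf T_j$ as a matrix from this frame to the frame of $\xi_j$. The two frames differ by a rotation of angle $\iota_j\epsilon_j^2+O(\epsilon_j^4)$. By \eqref{T} and Lemma \ref{LemUnb},
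\[
\mathsf T_j=I+\iota_j\epsilon_j^2\mathsf B+\epsilon_j^3\mathsf C+O(\epsilon_j^4),\qquad\mathsf B=\begin{pmatrix}0&1\\0&1\end{pmatrix},\quad\mathsf C=\begin{pmatrix}1/3&1/3\\1&1\end{pmatrix}.
\]
Let $d_j=\sum_{i\le j}(\iota_i\epsilon_i^2+\frac32\epsilon_i^3)$, and choose $\iota_j$ opposite in sign to $d_{j-1}$. Then $d_j=O(\epsilon_j^2)$, and
\[
(I-d_j\mathsf B)\,\mathsf T_j\,(I-d_{j-1}\mathsf B)^{-1}=I+j^{-1}(\mathsf C-\tfrac32\mathsf B)+O(j^{-4/3}).
\]
The matrix $\mathsf C-\frac32\mathsf B$ has trace $-1/6$ and determinant $1$. Its eigenvalues are non-real, with real part $-1/12$. The errors are summable, so both singular values of $\mathsf T_{N-1}\cdots\mathsf T_j$ are $\approx(j/N)^{1/12}$.

The shape matrices satisfy $M_j=\mathsf T_jM_{j-1}$. Let $\Delta v=v(\xi_N)-v(\xi_{N-1})$, so that $|\Delta v|\approx N^{-1/3}$. We choose $M_{N-1}$ symmetric, with eigenvalue $B^2$ along $\Delta v$ and eigenvalue $B^{-1}$ across it. The singular values of $M_{j-1}$ are then
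\begin{equation}\label{sing}
\approx B^2(N/j)^{1/12}\qquad\text{and}\qquad\approx B^{-1}(N/j)^{1/12}.
\end{equation}
In all $N$ converters we take $W=B$ and $\ell=10\|M_{j-1}\|$.

\subsection{The last converter}\label{SecLast}
Let $Y=N_{n+1}^{9/8}B^{-3}$. For $j=N$, choose $\n$ so that $c_a,c_b>0$ and $c_b/c_a=Y$. Then $\n$ is almost orthogonal to $v_a-v_k$, and $c_b\approx\n\cdot\Delta v\approx N^{-1/3}$. We have $\mathsf T_N\Delta v=Y\Delta v$ and $\|\mathsf T_N\|\approx Y$. Hence $M_N$ has singular values $\approx YB^2$ and $\approx B^{-1}$, and its long axis makes an angle $o(1)$ with $\xi_N^\perp$.

Define $L_{n+1}/L_n$ to be the smaller singular value, and $R=\lambda_{n+1}/\lambda_n=|\xi_N|/\mu^*$. This gives \eqref{rec}. We prescribe the outgoing profile $f_N=(\varphi\otimes\varphi)\circ O$, where $O$ is the orthogonal matrix on the right in the singular value decomposition of $M_N$. The outgoing packet is then a slab with the dimensions required in stage $n+1$. By \eqref{first}, the change of units multiplies $\|a\|_{L^2(dX)}^2$ by $R^{7/2}$. So the slab has strength $A_{n+1}$ when the action has a suitable value
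\begin{equation}\label{action}
\mathcal A\approx R^{-7/2}A_{n+1}^2N_{n+1}^{9/8}.
\end{equation}
Since $7/3-9/8>6/5$, we have $\mathcal A\le N^{-6/5}$ for small $\theta$.

For $j<N$ we have $\mm\approx c_a\approx c_b\approx j^{1/3}$. From \eqref{convpar} and \eqref{sing},
\[
\nu_j\lesssim B^2(j/N)^{1/12}j^{-2/3},\quad\kappa_j\lesssim\mathcal AB^2\quad(j<N),\qquad\nu_N\approx B^{-1},\quad\kappa_N\lesssim N^{2/3}\mathcal AB^2.
\]
Therefore $\sum_j(\nu_j^2+\kappa_j)\lesssim B^{-1}$. Remove the constants $c$ from \eqref{step}, and write each profile $f_j$ as $f_N$ minus the sum of the later increments. This is a contraction for the sequence $(f_j)$. We have proved the following.

\begin{lemma}\label{LemLadder}
For any sources $F=O(\eta^{1/2})$ there are profiles $f_0,\dots,f_{N-1}=O(1)$, each carried to the next by Lemma \ref{LemConv}, such that the ladder emits exactly the source slab of stage $n+1$. They are Lipschitz in $F$, with a constant that is an absolute power of $N$.
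\end{lemma}

\subsection{The supply chains}\label{SecSupply}
We must produce $N+1$ packets: the helpers and the first signal. Each comes from its own chain of amplifiers, in which the output of one gate is the pump of the next. The first $D$ gates are given by Lemma \ref{LemChain}(i). For the first signal, the $D$-th output is the signal itself. For a helper there is one more gate, whose pump we call the \emph{parent} of the helper.

If $j<N$, the idler in this gate has modulus $A^{-2}$. By Lemma \ref{LemUnb} and scaling, $\mm\approx A^{-7/2}$ and $|v_0-v_1|\approx A^{-2}$. The vector $v_2-v_1$ is almost parallel to $k_j$. The vector $v_0-v_1$ is almost orthogonal to $k_j$, with cosine $\approx A^{-1}$. Of the two mirror images, we choose the one for which $v_0-v_1$ lies on the same side of $k_j$ as $v(\xi_{j-1})$.

If $j=N$, we use Lemma \ref{LemChain}(ii) to obtain $\mm\approx1$ and
\begin{equation}\label{copl}
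v_0-v(k_N)=b\,\big(v(\xi_{N-1})-v(k_N)\big),\qquad0<b\approx N^{-1/3}.
\end{equation}

The $i$-th output of a chain, when it is used as a pump, is a slab of strength $A^{-1}$, thickness $A^{2i}$ and length $N^{1/12}B^3A^{15(D-i)}$. We orient it almost along the vector $v_1-v_0$ of its next gate, in such a way that $c_1,c_2>0$ and $\Gamma=A$ there. Thus $c_2\approx1$ and $c_1\approx\mm^2A^{-4}\gtrsim A^{-11}$.

We check \eqref{amphyp} with the help of \eqref{amppar}. When the output is a slab or a helper, $\n',w_1,\ell_1$ are its normal, its thickness and its parameter $\ell$.
\begin{itemize}
\item For a slab, $\gamma_0,\gamma_2\approx1$ by Lemma \ref{LemChain}(i)(b). So $Q=1$, $w\approx A^{-2}$ and $\kappa\approx A^{-2}$.
\item For a helper with $j<N$, \eqref{convamp} gives $Uw_1\approx A$. Also $\gamma_0\approx A^{-2}$ and $\gamma_2\approx1$. So $Q=A$, $w\approx A^{2D}/B$ and $\kappa\approx A^{-3}$.
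\item For the last helper, $Uw_1\approx AN^{-2/3}Y^{-1/2}$ and $\gamma_2\approx1$. By \eqref{copl}, $\gamma_0=bc_a\approx N^{-2/3}Y^{-1}$, and the vector $\m$ is the same in the amplifier and in the converter. So $Q=A$, $w\approx A^{2D}/B$ and $\kappa\approx A^2N^{-2/3}$.
\item For the first signal, take $w_1=\ell_1=\|M_0\|$ and any $\n'$ with $\gamma_0,\gamma_2\approx1$. Then $Q=B^3$, $w\le N^{-1/12}$ and $\kappa\lesssim\mathcal AB^3$.
\end{itemize}
The condition $|\zeta|\le A$ covers a length $\lesssim A^{12}\ell_1$ of the pump, which lies in its flat part.

The first gates of all chains use the source slab as pump. Their outputs are translates of each other, because the first two steps of all chains are the same. The output and the idler are slower than the pump, so $c_1,c_2\approx1$ and $\Gamma\approx A$. We space the $N+1$ outputs along the slab at intervals $A^2$ in $\zeta$. They occupy a length $\lesssim N^{13/12}B^5\ll N^{9/8}$, so they fit in the flat part.

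All packets here and in section \ref{SecZero} have size at most $N^C$, and the fields defining their classes have length at most $N^C$ in $(\tau,X)$. We fix $C_1$ larger than this exponent.

\section{The cascade, II: positions}\label{SecPos}

Let $E=N^{C_2}$, and let $Z$ be a given point on the line of the source slab. A \emph{segment} is the part of a line between two of its gates. Each signal except the last exists only along its segment, up to a time $O(N^{C_1})$ at either end. The other packets persist after their last gate.

\begin{lemma}\label{LemPos}
The gates can be placed after $Z$, within distance $N^4E$ of it, with the following properties. Every segment, except those of the source slab, is run forward in time and lasts at least $E$. Two packets without a common gate have their lines at distance at least $N^{4C_1}$ whenever both exist.
\end{lemma}

\begin{proof}
{\bf Step 1.} The condition that adjacent gates differ by a multiple of the relevant $V_e$ defines an affine space of configurations, of dimension $\lesssim N$. The lateral offsets of the gates on the source slab are kept fixed.

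Start the ladder at $Z+(N^3E,0)$ and give its segments duration $2E$. The vector from $Z$ to any gate of the ladder makes an angle $o(1)$ with the time axis. By Lemma \ref{LemChain}(i)(a), it is a combination of the directions of the corresponding chain with all coefficients at least $2E$. This is our reference configuration. Every configuration in the ball of radius $E/2$ around it has the required durations.

{\bf Step 2.} A \emph{triple} consists of a line $S$ and two lines that meet $S$ at different gates. Call it \emph{good} if the determinant of the three directions is at least $N^{-C}$ in modulus. We claim that all triples are good, with the following possible exceptions:
\begin{enumerate}
\item[(a)] three signals;
\item[(b)] the source slab with two parallel lines;
\item[(c)] the last helper, with its parent and the signal $\xi_{N-1}$.
\end{enumerate}
If $S$ is the source slab, the claim is the non-collinearity of velocities in a gate. If $S$ is another slab or the first signal, it follows from Lemma \ref{LemChain}(i)(b).

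Let $S$ be a helper $k$. By Lemma \ref{LemUnb}, both adjacent signals have $(v(\xi)-v(k))\cdot k=-\frac12+O(\epsilon)$, and $v(\xi)-v(k)$ is almost orthogonal to $k$. The relative velocity of the idler is not almost orthogonal to $k$. For $j<N$, that of the parent lies on the same side of $k$ as $v(\xi)$, but has a positive component along $k$. For $j=N$, the parent and $\xi_N$ form a good triple with $S$ by \eqref{copl}, since the velocities in the last converter are not collinear.

Let $S$ be a signal $\xi$. The relative velocities of the adjacent signals are almost orthogonal to $\xi$, and those of its helpers $k,k'$ are almost parallel to $\xi$. Only the triple $(k,S,k')$ remains. It is clearly good when the signs $\iota$ differ. When they agree, $|k-k'|\lesssim\epsilon^2$. Also $\omega(\xi)-\omega(\xi-k)=\omega(\xi+k')-\omega(\xi)$, so Taylor's formula gives $v(\xi)\cdot(k-k')\approx\epsilon$ and $|k-k'|\approx\epsilon^2$. The line through $v(k)$ and $v(k')$ is orthogonal to $k+k'$. Its distance from $v(\xi)$ is thus $\frac12+O(\epsilon)$. This proves the claim.

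{\bf Step 3.} Fix two lines $e,e'$ without a common gate. If both are signals, they never exist at the same time. If they are the parent and the signal in (c), then by \eqref{copl} the lines cross a time $\gtrsim N^{-1/3}E$ after the last converter. They are therefore well separated while the signal exists.

In all other cases let $\varpi$ be a unit covector that annihilates $V_e$ and $V_{e'}$. In case (b), choose it to be $\approx1$ on the direction of the source slab. The distance between the lines is at least $|\varpi(e)-\varpi(e')|$, and this difference is an affine function of the configuration. We show that its gradient is at least $N^{-C}$.

In each chain, remove three consecutive segments whose gates lie on neither $e$ nor $e'$, with their two inner gates. Two trees remain, one containing the source slab and one containing the ladder. The removed directions form a good triple. So any change of durations in the trees, and any translation of the second tree, extends to a change of the whole configuration with a loss $N^C$.

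If $e$ and $e'$ lie in different trees, we translate. Otherwise consider the sequence of lines along the path from $e$ to $e'$. Exceptional triples can be consecutive only if both are of type (a). Hence we are in case (b), or the sequence contains a good triple. In either case the path contains a segment $S\ne e,e'$ with $|\varpi(V_S)|\ge N^{-C}$, and we change its duration.

The pair is therefore too close on a fraction $\lesssim N^{C+4C_1}/E$ of the ball. There are $\lesssim N^2$ pairs, so a suitable configuration exists if $C_2$ is large.
\end{proof}

After the last converter, we let the new source slab travel for a time $N^{C_3}$. We call this its \emph{flight}. The endpoint is the point $Z$ of the next stage.

\section{The cascade, III: the initial stage}\label{SecZero}

In stage $0$ we have $g=1$ and $N=N_0$. This stage is a ladder whose first signal and helpers are created directly by the pressure.

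\subsection{The collinear ladder}
Two frequencies $(\mu,0)$ and $(k,0)$, with $\mu,k>0$, resonate exactly when $4(1+\mu^2)(1+k^2)=9\mu k(\mu+k)^2$. For large $\mu$, the implicit function theorem gives a solution for which $\mu k=\frac49+O(\mu^{-2})$ is analytic in $\mu^{-2}$. For this triad,
\begin{equation}\label{col}
|v_a|=\tfrac32\mu^{1/2}(1+O(\mu^{-2})),\quad|v_k|=\tfrac34\mu^{1/2}(1+O(\mu^{-2})),\quad|v_b-v_a|\approx\mu^{-3/2},\quad\mm\approx\mu^{1/4}.
\end{equation}
Let $\mu_0=\log N$ and $\mu_j=\mu_{j-1}+k(\mu_{j-1})$. Then $\mu_j^2=\mu_0^2+(\frac89+o(1))j$. We stop at the first even $J$ with $\mu_J\ge N$, so that $J\approx N^2$ and $\sum\mu_j^{-2}\lesssim\log N$.

These converters have $\n=(1,0)$. By \eqref{col}, $c_b/c_a=(\mu_j/\mu_{j-1})(1+O(\mu_j^{-4}))$. We may thus take
\[
M_j=\operatorname{diag}(s_j,N^{-9/8}),\qquad s_J=1,\qquad s_j\approx\mu_j/N.
\]
In this stage we always take $\ell=10|M^T\m|$.

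The last converter uses a unit vector $k$ from Lemma \ref{LemUnb}, with $W=N^{-9/8-1/100}$ and with the normal for which $c_b/c_a=N^{5/8}$. Then $c_b\approx N^{-1/2}$, and $|M_J^T\n|\approx|M_J^T\m|\approx N^{-1/2}$. By \eqref{T}, the matrix $M_{J+1}$ has norm $\approx N^{1/8}$ and determinant $N^{-1/2}$. Its long axis is almost orthogonal to the frequency. Its smaller singular value is $\approx N^{-5/8}$, and the ratio of the two is $\approx N^{3/4}\approx N_1^{9/8}$. As in subsection \ref{SecLast}, we obtain the source slab of stage $1$ and the first line of \eqref{rec}. By \eqref{action}, $\mathcal A\approx A_1^2N^{-11/4}$.

For $j\le J$, choose $W_j\approx N^{-1-1/100}\mu_j^2$ in such a way that $\kappa_{2i-1}=\kappa_{2i}$, and let the chirps alternate. From \eqref{convpar},
\[
\nu_j\approx N^{-1/100}\mu_j^{-1},\quad\kappa_j\approx\mu_j^{-1/2}\mathcal AW_jN^{9/8}\le N^{-1.1},\qquad\nu_{J+1}\approx N^{-1/100},\quad\kappa_{J+1}\le N^{-1}.
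\]
The field $\mathsf E$ is the same in the first $J$ converters. Hence the terms of \eqref{step} that are linear in $\kappa$ cancel in each pair of steps. Since $\sum(\nu_j^2+\kappa_j^2)\lesssim N^{-1/100}$, Lemma \ref{LemLadder} holds for this ladder too.

By \eqref{convamp}, the quantity $\omega_e\|a_e\|_{L^2(dX)}^2$ is $\approx A^2N^{-9/8}/W_j$ for the $j$-th helper. For the last helper it is $\approx A^2N^{-3/2}/W$. All helpers have frequency at most $1$, and the first signal has frequency $\log N$. Summing over these initial packets,
\begin{equation}\label{init}
\sum_e\langle\xi_e\rangle^{2s}\omega_e\|a_e\|_{L^2(dX)}^2\lesssim N^{-1/10}.
\end{equation}

\subsection{Positions}
Place the $j$-th gate at time $jE$. At time $(j+1)E$, helper $j+1$ is ahead of helper $j$ by $(\frac34+o(1))\mu_j^{1/2}E$. It is also faster, by $(\frac16+o(1))\mu_j^{-3/2}$. Since $j+1\le(\frac98+o(1))\mu_j^2$, it is ahead by at least $\frac12\mu_j^{1/2}E$ at all times $\tau\ge0$. Each collinear signal lies ahead of the helpers it has passed and behind the others. The last helper crosses the axis with transverse speed $\approx1$, far ahead of the other helpers. So the conclusions of Lemma \ref{LemPos} hold for $\tau\ge0$. The stage ends with a flight of duration $N^{C_3}$.

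\subsection{The whole cascade}
In physical units, flight $n$ lasts $L_n\lambda_n^{-1/2}N_n^{C_3}$ and is directed along the first axis. Its length is $\approx L_nN_n^{C_3+1/3}$ for $n\ge1$, and $\approx L_0N_0^{C_3+1/2}$ for $n=0$. By \eqref{rec}, the durations and the lengths both decrease by a factor $\gtrsim N_n^{9\theta}$ from each stage to the next. So the stages accumulate at a time $T\le N_0^{C_\theta}$ and at a point, which we take as the origin.

Let $r_n$ be the distance from the start of stage $n$ to the origin. Then
\begin{equation}\label{radii}
L_n\le r_n,\qquad r_{n+1}\le r_n/100,\qquad r_n\le N_0^{C_\theta}N_n^{-8}.
\end{equation}
For $n\ge1$, the packets left behind by stage $n$ have bounded speed in the units of that stage. For $n=0$ they have at most $\frac12+o(1)$ times the speed of the outgoing slab. They therefore stay in $r_n/3\le|x|\le2r_n$ up to time $T$. The only packet that passes from $\Omega_n$ to $\Omega_{n+1}$ is the source slab. Fix a smooth radial partition of unity $\chi_n$, subordinate to $\Omega_n$, with transitions in $r_n/7\le|x|\le r_n/5$.

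\section{Geometric optics: proof of Proposition \ref{PropApp}}\label{SecWKB}

\subsection{Zones}
From now on, the amplifiers on one source slab count as a single gate. Consider a packet that joins two gates, and divide its segment, or its flight, into thirds. The \emph{zone} of the earlier gate extends to the end of the middle third. The zone of the later gate begins at the start of the middle third, and lasts up to time $T$. A packet with only one gate lies entirely in the zone of that gate.

A family of envelopes, or of sources, is \emph{admissible} if in each zone it belongs to the class of the corresponding gate.

\subsection{Reduction to the envelope equations}
Rescale $(t,x,y)$ by $(\lambda^{3/2},\lambda,\lambda)$, and $(h,\Phi,P)$ by $(\lambda,\lambda^{1/2},\lambda^{-1})$. This replaces the term $h$ in $\BB$ by $gh$. Let $f=\Phi|_{y=0}$, and expand \eqref{WW} formally, using
\begin{equation}\label{formal}
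\Phi=\sum_j\frac{y^j}{j!}|\nabla|^jf,\qquad\KK=\partial_th-|\nabla|f+\dv\int_0^h\nabla_x\Phi\,dy.
\end{equation}
We look for $h=\sum_\Theta h_\Theta(\tau,X)e^{i\Theta}$, and similarly for $f$. Near any point, $\Theta=(\xi_\Theta\cdot X-\omega_\Theta\tau)/\eta$ runs over the integer combinations of the phases of one gate. On a harmonic $\Theta\ne0$, the operator $|\nabla|$ means the Taylor series of $|\xi_\Theta-i\eta\nabla_X|$. This is a series of differential operators.

The mean part of $\KK=0$ reads $\partial_\tau h_0-|\nabla_X|f_0=\mathcal S$, where $\mathcal S$ is minus the slow divergence of the mean of $\int_0^h\nabla_x\Phi\,dy$. We solve it by setting
\begin{equation}\label{mean}
h_0=\int_{-\infty}^\tau\Pi\mathcal S,\qquad|\nabla_X|^jf_0=-|\nabla_X|^{j-1}(1-\Pi)\mathcal S.
\end{equation}
Here $\Pi$ is a smooth cutoff to slow frequencies $\lesssim N^{-2C_1}$. We truncate all these kernels at distance $N^{3C_1}$, at a negligible cost. Across stages, we apply \eqref{mean} to $\chi_n\mathcal S$ with the parameters of stage $n$, and sum over $n$.

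\begin{lemma}\label{LemRed}
Let $a=(a_e)$ be admissible envelopes of size $O(N^C)$. There are real series $h,f$ with $h_{\Theta_e}=\eta\mathfrak h_ea_e$ and $f_{\Theta_e}=O(\eta N^C)$, whose harmonics other than $\pm\Theta_e$ are $O(\eta^2N^C)$, such that $\KK=0$ and
\[
\BB=\BB_0+\Big(-i\eta^2\sum_e(2\omega_e/|\xi_e|)^{1/2}\big(V_ea_e-\mathcal Q_e(a)-\PP_e[a]\big)e^{i\Theta_e}+\text{c.c.}\Big).
\]
Here $\BB_0=O(\eta^2N^C)$ is a mean term, and $\mathcal Q_e$ is the right-hand side of \eqref{TW}. The family $\PP[a]$ is an admissible source. It is $O(\eta N^C)$, and it is $\eta N^C$-Lipschitz in $a$.
\end{lemma}

\begin{proof}
{\bf Step 1.} The unknowns are $\mathcal S$, the $f_\Theta$ with $\Theta\ne0$, and the $h_\Theta$ with $\Theta\ne0,\pm\Theta_e$. For $\Theta\ne0,\pm\Theta_e$ we impose $\KK_\Theta=\BB_\Theta=0$. The leading part of these equations is the matrix
\[
\begin{pmatrix}-i\omega_\Theta&-|\xi_\Theta|\\g+|\xi_\Theta|^2&-i\omega_\Theta\end{pmatrix},\qquad\text{with determinant }\omega(\xi_\Theta)^2-\omega_\Theta^2.
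\]
Its inverse is $\lesssim_\Theta N^C$, by Lemma \ref{LemHarm}. For $\Theta=\pm\Theta_e$ we impose only $\KK_\Theta=0$, and solve for $f_\Theta$. Every other term has an extra factor $\eta$, coming from a slow derivative or from an additional amplitude. We thus obtain a contraction with constant $\eta N^C$, once we check that the operations respect the classes.

{\bf Step 2.} The fields of a gate have constant coefficients and form a basis, so a slow derivative costs $N^C$. In a converter, the phases $A\vartheta_e$ add in the same way as the $\Theta_e$, and they cancel in mean terms.

Each term of a nonzero harmonic is a product of derivatives of envelopes, of their conjugates and of mean terms, all taken at the same point. A term with phase $\Theta_e$ contains either the envelope of $e$, or both other envelopes of the gate. It therefore has the support required of a source for $e$. If $e$ is an output or an idler, the term contains $u_1$ or $u_2$, so it also has the weight $e^{-G}$.

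Each term of $\mathcal S$ and $f_0$ is supported within distance $O(N^{3C_1})$ of the packets. By Lemma \ref{LemPos} and section \ref{SecZero}, the only packets that close to a given one share a gate with it, and they are in the zone of that gate. Convolution commutes with the fields of the gate, so $f_0$ has the required bounds.

The function $h_0$ also contains contributions left by other packets at earlier times. Write a field of the gate as $Z^0\partial_\tau+Z'\cdot\nabla_X$, with coefficients at most $N^{C_1}$. The first part gives $Z^0\Pi\mathcal S$, which is local and has just been treated. The second part falls on the kernel of $\Pi$ and costs nothing. By induction, all derivatives of $h_0$ along the fields are bounded by $N^C$ times seminorms of $\mathcal S$, with $C$ independent of their number.

{\bf Step 3.} It remains to compute $\BB_{\Theta_e}$. After eliminating $f_{\Theta_e}$, its linear part is
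\[
\frac{(-i\omega_e+\eta\partial_\tau)^2+\omega^2(\xi_e-i\eta\nabla_X)}{|\xi_e-i\eta\nabla_X|}\,\eta\mathfrak h_ea_e=-\frac{2i\omega_e\mathfrak h_e}{|\xi_e|}\eta^2V_ea_e+O(\eta^3N^C).
\]
The only other term of order $\eta^2$ is the resonant quadratic term. Its coefficient is not affected by a quadratic change of unknowns, so we may compute it in the canonical variables $(h,\phi)$. The cubic part of the Hamiltonian is $\frac12\int h(|\nabla\phi|^2-(|\nabla|\phi)^2)$. Insert
\[
h=\sum\mathfrak h_ea_ee^{i\Theta_e}+\text{c.c.},\qquad\phi=-i\sum\omega_e|\xi_e|^{-1}\mathfrak h_ea_ee^{i\Theta_e}+\text{c.c.}
\]
The mean quadratic energy density is $\sum\omega_e|a_e|^2$. The mean cubic density is $\mm\bar a_0a_1a_2+\text{c.c.}$, with $\mm$ as in \eqref{coup}. Applying $-i\partial/\partial\bar a_e$ gives \eqref{TW}.
\end{proof}

\subsection{Solving the envelope equations}
Let $F=O(\eta^{1/2})$ be an admissible source. On a packet that joins two gates, take a smooth function $\psi(\tau)$ that passes from $1$ to $0$ within the middle third. Assign $\psi F_e$ to the earlier gate and $(1-\psi)F_e$ to the later one. This respects the classes, since $E\gg N^{C_1}$.

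First solve the ladders by Lemma \ref{LemLadder}. Then solve the amplifiers by Lemma \ref{LemAmp}, with the outputs prescribed in subsection \ref{SecSupply}. On each packet, the outgoing state $a_e^{free}$ of the earlier gate equals the incoming state of the later one. We join the two solutions by setting, in the middle third,
\[
a_e=a_e^{free}-\int_\tau^\infty\psi F_e+\int_{-\infty}^\tau(1-\psi)F_e,
\]
with the integrals taken along $V_e$. This function belongs to both classes. We obtain admissible envelopes $a[F]$, which are $N^C$-Lipschitz in $F$ and satisfy $V_ea_e=\mathcal Q_e+F_e$.

In stage $0$, we also multiply the sources and the resulting envelopes by a cutoff $\chi(\tau/E)$ that passes from $0$ to $1$ within $0<\tau<E/3$. For the initial packets this leaves an extra error
\begin{equation}\label{switch}
E^{-1}\chi'(\tau/E)\,a_e^{free}+O(\eta^{1/2}N^C),\qquad0<\tau<E/3.
\end{equation}

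Now iterate the map $F\mapsto\PP[a[F]]$, starting from $F=0$. Each source slab is prescribed exactly, and $h_0$ at a point of its flight depends only on the time spent within distance $O(N^{3C_1})$ of that point. Hence, near the middle third of a flight, each iterate depends only on the prescribed slab. The estimates for one stage thus involve only that stage and the two adjoining flights. In each stage the map is a contraction with constant $\eta N^C$, uniformly in $n$. Its fixed point solves $V_ea_e=\mathcal Q_e+\PP_e[a]$, apart from \eqref{switch}.

We truncate the series as in subsection \ref{SecNot}, and return to physical variables. Let $h^\circ$ be the resulting surface. Let $-P^\circ$ be the sum of $\BB_0$ and the contribution of \eqref{switch} to $\BB$.

\subsection{The harmonic potential}
We must replace the formal potential in \eqref{formal} by a harmonic function. Write $f=\sum_mf^{(m)}$, where $f^{(m)}$ consists of the nonzero harmonics multiplied by $\chi_m$, and of the mean term produced by $\chi_m\mathcal S$. Let $\rho_m$ be the truncated series for $e^{y_m|\nabla|}f^{(m)}$. This series is legitimate, because $y_m$ times any frequency of a packet in $\Omega_m$ is $\lesssim N_m^{-1}$. The function $\rho_m$ has compact support in $\Omega_m$. Define
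\[
\Phi_m(t,x,y)=\frac1{2\pi}\int\frac{(y_m-y)\,\rho_m(t,x')}{(|x-x'|^2+(y_m-y)^2)^{3/2}}\,dx'.
\]
It is harmonic off $\operatorname{supp}\rho_m\times\{y_m\}$, a set that meets none of the layers $\mathcal L_n$. It is odd in $y-y_m$, and it equals $e^{(y-y_m)|\nabla|}\rho_m$ for $y<y_m$.

For $|y|\le y_m/2$, Taylor expansion of this multiplier shows that $\Phi_m$ differs from the formal potential of $f^{(m)}$ by a negligible function. Outside $\Omega_m$, and for $|y|\le1$, all derivatives of $\Phi_m$ are $\lesssim_jN_m^{-j}\langle x\rangle^{-3}$ for every $j$. For the nonzero harmonics, this follows by integration by parts. For the mean term, it follows from the factor $1-\Pi$ in \eqref{mean}, which makes the kernel decay rapidly beyond the slow distance $N^{2C_1}$.

These tails are negligible in terms of $N_m$, but not in terms of $N_n$ for $n\gg m$. We therefore flatten them at the origin. Fix $K'\gg K$. The functions $\xi^\alpha$ and $|\xi|\xi^\alpha$ are linearly independent. So there is a fixed finite-dimensional space of real functions $e^{y|\nabla|}\psi$, with $\widehat\psi\in C_c^\infty(\R^2\setminus\{0\})$, that realizes every harmonic jet of order $K'$ at the origin. Let $\Psi_m(t)$ be an element of this space with the same jet as $\Phi_m(t)$, chosen linearly. It is negligible in terms of $N_m$. Set
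\[
\Phi=\sum_m(\Phi_m-\Psi_m).
\]
The sum is finite for each $t<T$. Let $n\ge m+2$. By Taylor's formula and \eqref{radii}, the derivatives of order $k$ of $\Phi_m-\Psi_m$ on $\mathcal L_n$ are $\lesssim N_m^{-1}N_n^{-(K'-k)_+}$. Hence on $\mathcal L_n$ the function $\Phi$ agrees with the formal potential up to $N_n^{-K'/2}\langle x\rangle^{-3}$, with $K'/3$ derivatives.

\subsection{Conclusion}
Part (i) follows from Lemma \ref{LemRed} and \eqref{par}. In particular $|h^\circ|\ll y_{n+1}$ on $\Omega_n$, so the Taylor expansions \eqref{formal} are valid to all orders. This gives (iii) if $K'$ is large.

For (ii), let $\Xi$ consist of the harmonics $\pm\Theta_e$ of the gradient of the formal potential, divided by $\mp i\lambda^{3/2}\omega_e$. Then $\lambda|\mathcal W|+|\nabla\mathcal W|\lesssim\lambda^{3/2}\eta^2N^C$ during the time $\lesssim\lambda^{-3/2}\eta^{-1}N^C$ for which there are packets in $\Omega_n$. At earlier times only the tails of the $\Phi_m-\Psi_m$ contribute.

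For (iv), consider the source slab of stage $n$ after its gates. It is isolated, and its amplitude is still $\approx A$, by Lemma \ref{LemAmp}. By \eqref{first}, the curvature there reaches a size $\approx\lambda\eta A=A/L$.

Finally we estimate $P^\circ$. In $\Omega_n$, its mean part has size $\lambda\eta^2N^C$, and each spatial derivative costs $N^C/L$. It is supported in a set of area $L^2N^C$, during a time $L\lambda^{-1/2}N^C$. Its contributions to the two norms in \eqref{small} are thus
\[
\lesssim\eta N^{C(s+2)}\qquad\text{and}\qquad\lesssim\lambda\eta^2L\cdot L^{-1/2}\cdot L\lambda^{-1/2}N^{C(s+2)}=\eta^{1/2}\lambda^{-1}N^{C(s+2)}.
\]
By \eqref{par}, both are $\lesssim N^{-1}$ if $\theta$ is small in terms of $s$. The sum over $n$ converges uniformly in time, and it tends to $0$ as $N_0\to\infty$.

The term \eqref{switch} contributes $O(\eta_0N_0^C)$ to the first norm. The initial packets have disjoint supports, and $|\nabla|^{1/2}\langle\nabla\rangle^s$ acts on each as its value at $\xi_e$, up to $O(\eta_0N_0^C)$. By \eqref{init}, the contribution to the second norm is $\lesssim N_0^{-1/20}$. This completes the proof of Proposition \ref{PropApp}.

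\section{The kinematic condition: proof of Proposition \ref{PropKin}}\label{SecKin}

Let $\mathcal R=\KK(h^\circ,\Phi)$. Let $\mathsf X(t,a)$ and $\mathsf X^\circ(t,a)$ be the trajectories of $\nabla\Phi$ and of $\nabla\Phi+\mathcal Re_3$ that start at $(a,0)$. The second one stays on the graph of $h^\circ$.

Every $a\ne0$ lies in some $\Omega_n$ at distance $\gtrsim r_n$ from its boundary. As long as the trajectory remains in $\mathcal L_n$,
\[
\frac d{dt}\big(\mathsf X-\Xi(t,\mathsf X)\big)=\mathcal W(t,\mathsf X).
\]
The same equation holds for $\mathsf X^\circ$, with the additional term $\mathcal R\,(e_3-\partial_y\Xi)$. By (ii) and (iii), both trajectories move by $\lesssim\lambda^{-1}\eta N^C\ll\min(y_{n+1},r_n)$. So they remain in $\mathcal L_n$ up to time $T$.

The map $\mathrm{id}-\Xi$ is close to the identity in $C^1$, and $\int\sup|\nabla\mathcal W|\,dt\ll1$. By Gronwall's inequality, $\nabla_a\mathsf X$ and $\nabla_a\mathsf X^\circ$ stay within $o(1)$ of their initial value. Each higher derivative solves a linear equation with the same integrable coefficient, and with a source that is polynomial in the lower derivatives. By (i), the derivatives of order at most $s+6$ are therefore $\lesssim N^{C_\theta}$. The same argument applied to the difference gives
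\[
|\partial_a^\alpha(\mathsf X-\mathsf X^\circ)|\lesssim N^{C_\theta-K}\langle a\rangle^{-3},\qquad|\alpha|\le s+5.
\]

For $t<T$ the field $\nabla\Phi$ is smooth at the origin as well. The horizontal component of $\mathsf X(t,\cdot)$ is thus a diffeomorphism of $\R^2$, close to the identity in $C^1$. The image of $\mathsf X(t,\cdot)$ is the graph of a smooth function $h$, which satisfies $\KK(h,\Phi)=0$. Inverting the horizontal components costs another factor $N^{C_\theta}$, so the bound on $h-h^\circ$ follows for large $K$. The remaining regularity statements follow from (i). \qed

\section{Analysis of phase functions}\label{SecPhase}

\subsection{Unbalanced triads}

\begin{lemma}\label{LemUnb}
Let $0\le g\le1$, let $\xi=(\mu,0)$ with $\mu$ large, and put $\epsilon=\mu^{-1/2}$ and $\omega_k=\sqrt{1+g}$. For each $\iota=\pm1$ there is a unit vector $k$ with $\omega(\xi+k)=\omega(\xi)+\omega_k$ and
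\[
k=(\tfrac23\omega_k\epsilon,\iota)+O(\epsilon^2),\qquad v(\xi+k)-v(\xi)=\tfrac32\epsilon\big[(\tfrac13\omega_k\epsilon,\iota)+O(\epsilon^2)\big].
\]
Both $v(\xi)\cdot k$ and $v(\xi+k)\cdot k$ equal $\omega_k+O(\epsilon)$, and $\mm\approx\mu^{1/2}$.
\end{lemma}

\begin{proof}
We have $v(\xi)=(\frac32\epsilon^{-1},0)+O(\epsilon^3)$ and $\nabla^2\omega(\xi)=\frac32\epsilon\operatorname{diag}(\frac12,1)+O(\epsilon^5)$. The third derivatives are $O(\epsilon^3)$. The intermediate value theorem and Taylor's formula give all the claims but the last. The bracket in \eqref{coup} equals $(\frac43\omega_k^2-\frac12)\mu+O(\mu^{1/2})$, and the prefactor is $\approx\mu^{-1/2}$.
\end{proof}

\subsection{Higher harmonics}

\begin{lemma}\label{LemHarm}
In any of our gates, let $\Theta=m_1\Theta_1+m_2\Theta_2$, with $m\in\mathbb Z^2$ fixed and $\pm m\notin\{0,1\}^2$. For large $N$,
\[
\big|\omega(\xi_\Theta)-|\omega_\Theta|\big|\gtrsim_mN^{-3}.
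\]
Moreover $|\xi_\Theta|\gtrsim_mN^{-1}$ for every fixed $m\ne0$.
\end{lemma}

\begin{proof}
Let $n\ge1$. The angle between $\xi_1$ and $\xi_2$ is bounded away from $0$ and $\pi$, which gives the second claim. Consider on $\R^2$ the function
\[
F(m)=|m_1\xi_1+m_2\xi_2|^{3/2}-m_1\omega_1-m_2\omega_2.
\]
On bounded sets it is strongly convex, with modulus $\gtrsim N^{-1/3}$. At the four corners of the unit square it is $O(N^{-1})$, because $g\le N^{-2}$. For any other lattice point $m$, some corner is a convex combination of $m$ and the two adjacent corners, in which $m$ has a weight in $[c_m,1/2]$. Therefore $F(m)\gtrsim_mN^{-1/3}$. Apply this to $m$ and to $-m$, and use $\omega(\xi)\ge|\xi|^{3/2}$.

Let $n=0$. Then $\xi_1=\xi$ with $\log N\le|\xi|\lesssim N$, and $\xi_2=k$ with $|k|=1$ or $|k|\approx|\xi|^{-1}$. If $|m_1|\ge2$, the ratio $\omega(\xi_\Theta)/|\omega_\Theta|$ tends to $|m_1|^{1/2}$. If $m_1=0$, its square is $(1+m_2^2|k|^2)/(|m_2|(1+|k|^2))$, which stays away from $1$. If $|m_1|=1$, use the function $t\mapsto\omega(\xi+tk)-\omega(\xi)-t\omega(k)$. It vanishes at $0$ and $1$, and its second derivative is $\gtrsim|k|^2|\xi|^{-1/2}$ on bounded intervals. The bound on $|\xi_\Theta|$ is immediate.
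\end{proof}

\subsection{Chains of decays}

A \emph{decay} $\xi\to\xi'$ is a resonant triad $\xi=\xi'+\xi''$. Its \emph{outgoing} directions are those of $v(\xi')-v(\xi)$ and $v(\xi'')-v(\xi)$. Its \emph{incoming} directions are those of $v(\xi)-v(\xi')$ and $v(\xi'')-v(\xi')$. Directions are taken modulo $\pi$. The decay is \emph{symmetric} if $|\xi'|=|\xi''|$.

\begin{lemma}\label{LemChain}
There is $c_0>0$ such that, for every large $\mu_*$, there are $D\ge30$ and $\mu^*$ for which the following holds when $g$ is small.

(i) If $|\xi_0|=\mu^*$ and $1\le|\xi_D|\le\mu_*$, there are decays $\xi_0\to\xi_1\to\dots\to\xi_D$, with $\xi_1,\xi_2$ independent of $\xi_D$. They lie in a compact family with $\mm\ne0$ and non-collinear velocities. Moreover:

(a) the convex hull of the $v(\xi_i)$ contains a fixed disc centered at $0$;

(b) the incoming directions of each decay make angles at least $c_0$ with the outgoing directions of the next. Those of the last decay make angles at least $c_0$ with $\xi_D$, with $\xi_D^\perp$, and with the outgoing directions of a symmetric decay of $\xi_D$.

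(ii) Let $k,u$ be unit vectors with $|u\cdot k|$ small. There is a decay $\xi\to k$ for which $v(\xi)-v(k)$ is a positive multiple of $u$. It tends to a symmetric decay as $|u\cdot k|+g\to0$. Its velocities are uniformly non-collinear, and $\mm\approx1$.
\end{lemma}

In the construction, $\mu_*$ is fixed large enough that the errors $O(\epsilon)$ in Lemma \ref{LemUnb} are much smaller than $c_0$.

\begin{proof}
Let $g=0$ and $|\xi|=1$. Up to reflection, a decay is determined by $r=|\xi'|\in(0,1)$, since $|\xi''|=(1-r^{3/2})^{2/3}$. The angle $\vartheta(r)$ between $\xi$ and $\xi'$ lies in $(0,\pi/2)$. In complex notation $\bar\xi v(\xi)=\frac32\omega(\xi)$, so the resonance gives
\[
\bar\xi\,\big(v(\xi)-v(\xi'')\big)=\bar\xi'\,\big(v(\xi')-v(\xi'')\big).
\]
Hence the three velocities are not collinear. With $q=r^{3/2}$,
\[
\big(v(\xi)-v(\xi')\big)\cdot\xi'=\tfrac34\big(1-2q+q^{4/3}-(1-q)^{4/3}\big).
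\]
This function has a simple zero at the symmetric decay $q=1/2$. There $\cos\vartheta=2^{-1/3}$, and the bracket in \eqref{coup} is a positive multiple of $2\cos^2\vartheta-4(1-\cos\vartheta)>0$. Part (ii) follows from the implicit function theorem, applied to the appropriate mirror image.

For (i), let all decays turn counterclockwise. The coefficient $\mm$ is analytic in $r$. So are the outgoing directions, measured from $\xi$, and the incoming directions, measured from $\xi'$. None of the four directions is constant. For $v(\xi)-v(\xi')$ this follows from the last formula. By Lemma \ref{LemUnb}, each of the other three tends to $0$ at one end of $(0,1)$ and to $\pi/2$ at the other.

Also, $\vartheta$ is bounded and not constant, so it is not affine in $\log r$. Thus the Jacobian of
\[
(r,r')\mapsto\big(\log(rr'),\vartheta(r)+\vartheta(r')\big)
\]
does not vanish identically. We can therefore fix a pair $(r_a,r_b)$ near which this map is a diffeomorphism, $\mm\ne0$, and (b) holds for decays whose ratios alternate. This determines $c_0$.

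Use the ratios $r_a,r_b$ in the first two steps, and then $m$ copies of a nearby pair $(r,r')$, so that $D=2m+2$. In the coordinates $(\log|\xi|,\arg\xi)$, the endpoint covers a disc of radius $\gtrsim m$. For large $m$ and a suitable $\mu^*$, this disc contains all the required endpoints well inside it. The velocities turn by less than $\pi/2$ at each step, and by more than $2\pi$ in total, which gives (a). With $m$ fixed, all these properties persist for small $g$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABH} T. Alazard, P. Baldi and D. Han-Kwan, Control of water waves, arXiv:1501.06366.

\bibitem{ABZ} T. Alazard, N. Burq and C. Zuily, On the water-wave equations with surface tension, Duke Math. J. 158 (2011).

\bibitem{ABC} L. Alp\"oge, T. Buckmaster and M. P. Coiculescu, Finite-time singularity formation for the three-dimensional Euler equations, arXiv:2611.26772.

\bibitem{ABDP} J. A. Armstrong, N. Bloembergen, J. Ducuing and P. S. Pershan, Interactions between light waves in a nonlinear dielectric, Phys. Rev. 127 (1962).

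\bibitem{BDF} I. Barth, I. Y. Dodin and N. J. Fisch, Ladder climbing and autoresonant acceleration of plasma waves, arXiv:1504.00399.

\bibitem{Benney} D. J. Benney, A general theory for interactions between short and long waves, Stud. Appl. Math. 56 (1977).

\bibitem{CCGGP} A. Carballeira, G. Castro-L\'opez, E. Garc\'ia-Ju\'arez, J. G\'omez-Serrano and M. Pasquariello, Self-similar solutions for capillary water waves, arXiv:2611.31192.

\bibitem{CCFGG} A. Castro, D. C\'ordoba, C. Fefferman, F. Gancedo and J. G\'omez-Serrano, Finite time singularities for water waves with surface tension, J. Math. Phys. 53 (2012).

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation, Invent. Math. 181 (2010).

\bibitem{CMZ} D. C\'ordoba and L. Mart\'inez-Zoroa, Blow-up for the incompressible 3D-Euler equations with uniform $C^{1,1/2-\epsilon}\cap L^2$ force, arXiv:2309.08495.

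\bibitem{CS} D. Coutand and S. Shkoller, On the finite-time splash and splat singularities for the 3-D free-surface Euler equations, Comm. Math. Phys. 325 (2014).

\bibitem{DIPP} Y. Deng, A. D. Ionescu, B. Pausader and F. Pusateri, Global solutions of the gravity-capillary water-wave system in three dimensions, Acta Math. 219 (2017).

\bibitem{DIP} Y. Deng, A. D. Ionescu and F. Pusateri, Local well-posedness of wave kinetic equations associated with water waves, arXiv:2610.28549.

\bibitem{FMM} R. Feola, R. Montalto and F. Murgante, Quasi-resonant normal form and quadratic lifespan for 3D gravity-capillary water waves, arXiv:2604.20968.

\bibitem{GMS} P. Germain, N. Masmoudi and J. Shatah, Global solutions for the gravity water waves equation in dimension 3, Ann. of Math. 175 (2012).

\bibitem{GMSC} P. Germain, N. Masmoudi and J. Shatah, Global existence for capillary water waves, Comm. Pure Appl. Math. 68 (2015).

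\bibitem{IPT} M. Ifrim, B. Pineau and D. Tataru, Rough global solutions for 3D gravity waves with nonlocalized data, arXiv:2611.36584.

\bibitem{JMR} J.-L. Joly, G. M\'etivier and J. Rauch, Coherent and focusing multidimensional nonlinear geometric optics, Ann. Sci. \'Ecole Norm. Sup. 28 (1995).

\bibitem{LMMT} B. Langella, A. Maspero, F. Murgante and S. Terracina, Transfer of energy for pure-gravity water waves with constant vorticity, arXiv:2604.08343.

\bibitem{LR} Z. Lei and X. Ren, A simplified proof of finite-time blowup of Navier--Stokes with smooth forcing, arXiv:2611.41379.

\bibitem{PN} T. de Poyferr\'e and Q.-H. Nguyen, A paradifferential reduction for the gravity-capillary waves system at low regularity and applications, arXiv:1508.00326.

\bibitem{SW} G. Schneider and C. E. Wayne, Estimates for the three-wave interaction of surface water waves, European J. Appl. Math. 14 (2003).

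\bibitem{SOAS} H. Suchowski, D. Oron, A. Arie and Y. Silberberg, Geometrical representation of sum frequency generation and adiabatic frequency conversion, arXiv:0805.1517.

\bibitem{Tao} T. Tao, Finite time blowup for an averaged three-dimensional Navier--Stokes equation, J. Amer. Math. Soc. 29 (2016).

\bibitem{Wu} S. Wu, Global wellposedness of the 3-D full water wave problem, Invent. Math. 184 (2011).

\bibitem{ZF} V. E. Zakharov and N. N. Filonenko, Weak turbulence of capillary waves, J. Appl. Mech. Tech. Phys. 8 (1967).

\bibitem{Zheng} F. Zheng, Finite-time blowup of the Euler equation without forcing (expository notes), arXiv:2610.02509.

\bibitem{Zhu} H. Zhu, Control of three dimensional water waves, arXiv:1712.06130.

\end{thebibliography}

\end{document}
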